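\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}
\setlist[enumerate,1]{label={\rm(\thethm.\alph*)}, ref={\thethm.\alph*}}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\m}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Diff}{Diff}
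\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ld}{ld}

\title{Limits of 3-folds in characteristic at least 11}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in equal and in mixed characteristic, the special fiber of the
canonical model of a family of smooth or klt 3-folds is stable and
Cohen--Macaulay, provided the residue characteristic is at least $11$.
Stability also holds if the generic fiber has isolated non-klt singularities.
Neither the bound on the characteristic nor the bound on the dimension of the
non-klt locus can be improved.
\end{abstract}

\maketitle

Let $R$ be an excellent DVR with uniformizer $t$ and algebraically closed residue
field $k$ of characteristic $p>0$. We call a flat, finite type morphism
$X\to\Spec R$ \emph{locally stable} if $X$ is normal, $K_X$ is $\Q$-Cartier and
$(X,X_0)$ is log canonical, where $X_0:=(t=0)$. Relative canonical models of
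semi-stable families are the basic examples. The compactification proposed in
\cite{KSB} depends on $X_0$ being semi-log-canonical, and on the sheaves
$\omega_X^{[m]}$ commuting with restriction to $X_0$; see \cite{K-mod}.

Koll\'ar \cite{K-3fold} found locally stable families of 3-folds, in every
characteristic $p>0$, for which $X_0$ is not even $S_2$. Their generic fibers have
a curve of simple elliptic singularities. He left open whether limits of smooth
3-folds can behave in the same way. We show that, for $p\geq 11$, a curve of
non-klt singularities is the only possible cause.

\begin{thm}\label{main.thm}
Assume that $p\geq 11$. Let $X\to\Spec R$ be a locally stable family of 3-folds whose
generic fiber is klt outside a finite set. Then
\begin{enumerate}
\item\label{main-a} $X_0$ is semi-log-canonical, in particular $S_2$;
\item\label{main-b} $\omega_X^{[m]}|_{X_0}\cong\omega_{X_0}^{[m]}$ for every $m\in\Z$;
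\item\label{main-c} if the generic fiber is klt, then all the $\omega_X^{[m]}$ and
$\omega_{X_0}^{[m]}$ are CM.
\end{enumerate}
For each $p\leq 7$, there is a locally stable family of 3-folds with klt generic fiber for which
\eqref{main-c} and at least one of \eqref{main-a}, \eqref{main-b} fail.
\end{thm}

\begin{cor}\label{main.cor}
Assume that $p\geq 11$. Let $Y\to \Spec R$ be a projective, locally stable family
whose generic fiber is a klt 3-fold of general type. Assume that it has a relative
canonical model $X$. Then $X_0$ is a stable, CM 3-fold, and $\chi(\omega^{[m]})$ is the
same on both fibers of $X$, for every $m$. If $K_Y$ is semiample, then both fibers of $Y$
have the same $m$-th plurigenus for all sufficiently divisible $m$.
\end{cor}

\begin{proof}
The first claims follow by applying Theorem~\ref{main.thm} to $X$. If $K_Y$ is semiample,
we have a morphism $g\colon Y\to X$. The spectrum of $g_*\cO_{Y_0}$ is reduced, and it
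maps to $X_0$ by a birational universal homeomorphism. Semi-log-canonical schemes
are weakly normal in odd characteristic, so $g_*\cO_{Y_0}=\cO_{X_0}$.
Now use Serre vanishing on $X$.
\end{proof}

\begin{rem}
For families of surfaces, the $S_2$ property of the limit is proved for $p>5$ in \cite{ABP}.
In dimension 3, the closest result is due to Jiang \cite{Jiang}. He proves
Kawamata--Viehweg vanishing for 3-folds of Fano type when $p$ exceeds an unspecified
constant, relying on the boundedness of Fano 3-folds. Given plt blow-ups of 4-folds,
the method of \cite{HW} should turn this into a proof of \eqref{main-c} for $p\gg 1$.
Our argument is different. It uses no boundedness, and neither resolution nor the
minimal model program in dimension 4.

Theorem~\ref{main.thm} describes the canonical model; it does not assert that
semi-stable reductions or canonical models exist. We also do not treat pairs, or
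non-normal generic fibers.
\end{rem}

\begin{ques}
Is every 4-dimensional klt singularity CM if $p\geq 11$?
\end{ques}

The last claim of Theorem~\ref{main.thm} comes from letting $\mu_p$ degenerate to
$\alpha_p$. Quotients of this kind are studied in \cite{Posva}, following
\cite{Yasuda}.

\begin{exmp}\label{sharp.exmp}
For $p=5,7$, let $Y:=\PP^3\times\Aff^1_t$, with the vector field
$\partial x_i=x_{i+1}+itx_i$, where $0\leq i\leq 3$ and $x_4:=0$. For $p=2,3$, let
$Y:=(\PP^1)^3\times\Aff^1_t$, with $\partial u_i=u_i^2+tu_i$. In both cases
$\partial^p=t^{p-1}\partial$, and $\partial$ has a single zero $y$ on $Y_0$.
Let $X:=Y/\partial$, and let $x$ be the image of $y$. Then $K_X$ is $\Q$-Cartier,
$X_0\setminus\{x\}$ is smooth, and $X$ has toric, klt singularities over $t\neq0$.

In the first case, the $u_i:=x_i/x_0$ satisfy $\partial u_i=u_{i+1}+itu_i-u_1u_i$, and we
set $\deg u_i=i$. In the second case set $\deg u_i=1$. With $\deg t=1$, the field $\partial$
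has degree 1, so $x$ is the vertex of a graded affine chart $X'\subset X$.
The pull-back of $\omega_X$ is identified with $\omega_Y$ by
$\eta\wedge d(\tau^p)\mapsto(\partial\tau)^{p-1}\eta\wedge d\tau$, which raises
degrees by $p-1$. So the weighted blow-up of $x$ has log discrepancy $6-(p-1)\geq0$,
respectively $3-(p-1)>0$, for $(X,X_0)$. This blow-up is the $\Gm$-quotient of
$(X'\setminus\{x\})\times\Aff^1$. Log canonicity descends to the quotient, as one sees
using Gauss extensions of valuations. Thus $(X,X_0)$ is log canonical.

Locally on $Y_0\setminus\{y\}$ we can solve $\partial\tau=1$. A global solution would
extend across $y$, where $\partial$ vanishes. Hence $H^1(X_0\setminus\{x\},\cO)\neq0$, and
$X$ is not CM at $x$. It is CM elsewhere, so $H^3_x(\cO_X)$ is dual to $H^2_x(\omega_X)$.
Therefore $\cO_X$ or $\omega_X$ has depth 2 at $x$, and its restriction to $X_0$ is not $S_2$.
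A cyclic cover of degree prime to $p$, branched along a general, sufficiently ample divisor,
makes the canonical class ample.
\end{exmp}

The plan is to replace $X_0$ by a generic hypersurface that has an isolated non-klt point.
Either its local cohomology vanishes, or it is the tangent space of a semi-Abelian variety,
whose torsion points lift to $X$. The price is that the residue field becomes imperfect.
The bound $p\geq11$ comes from the surfaces with trivial canonical class that appear over this field.

\begin{say}[\textbf{Results that we use}]\label{use.say}
Schemes are excellent and have dualizing complexes. A field is called \emph{admissible} if
it is separably closed, $F$-finite, and of characteristic $p\geq11$. Its finite extensions
are admissible, and their degrees are powers of $p$. Log discrepancies are denoted by $\ld$.
\begin{enumerate}
\item\label{use-CM} Let $(Y,B)$ be dlt of dimension $\leq3$, with no residue characteristic
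$2$, $3$ or $5$. Then $\cO_Y(D)$ is CM for every $\Q$-Cartier $\Z$-divisor $D$, and the components
of $\lfloor B\rfloor$ are normal. See \cite{ABL,BK}, and \cite{Bhutani} for imperfect residue fields.

\item\label{use-dlt} A 3-dimensional, log canonical, local scheme $Z$ has a projective, crepant,
dlt modification $(Y,B)\to Z$, where $B$ is the exceptional locus, its components are $\Q$-Cartier,
and it supports a relatively ample divisor \cite{KW,K-rel}.

\item\label{use-diff} Let $C$ be a curve on a normal surface. The non-zero coefficients of
$\Diff_C(0)$ are $\geq\frac12$. At a plt point the coefficient is $<1$, and it is $0$ only if the surface is
regular there \cite[Section~3.3]{K-sing}.

\item\label{use-Kaw} Let $Y$ be a normal, projective surface over an algebraically closed
field of characteristic $>5$. Let $B$ be a reduced divisor with $|{-K_Y-B}|\neq\emptyset$.
Assume that $B\neq0$, or $K_Y\not\sim0$, or $Y$ is not canonical. Then
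$H^1(Y,\cO_Y(-\lceil L\rceil))=0$ for every ample $\Q$-divisor $L$ whose fractional part is supported on $B$.

Indeed, by \cite[Theorem~1.3]{Kawakami}, log resolutions of $(Y,B)$ lift to the Witt vectors if
$K_Y+B$ has Kodaira dimension $-\infty$, or if $K_Y+B\equiv0$ and $B\neq0$. By
\cite[Section~2.2]{Kawakami}, such a lifting gives the vanishing, even for nef and big $L$.
In the remaining case, apply this to the minimal resolution of the non-canonical points and its reduced
exceptional divisor.

\item\label{use-surf} Consider regular, projective varieties with $H^0(\cO)=\kappa$, an admissible
field. Curves of genus $\leq3$ and del Pezzo surfaces are smooth \cite{Tate,PW,BT}. Thus, by
\cite{Tanaka}, a surface whose canonical class is not pseudo-effective is an iterated blow-up
of $\PP^2$, or of a smooth $\PP^1$-fibration over a regular curve.

\item\label{use-val} Let $K$ be a function field and $v$ a divisorial valuation of
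$K(y_1,\dots,y_r)$. If $v|_K$ is non-trivial, then $v|_K=ew$, where $w$ is divisorial and $e\geq1$.
For a rational (pluri)canonical form $\Omega$ of $K$, the log order of
$\Omega\wedge\bigwedge d\log y_i$ along $v$ is at least $e$ times the log order of $\Omega$ along $w$.
This holds since $v$ has a center on $(\PP^1)^r_{\cO_w}$, where the closed fiber and
the divisors $y_i=0,\infty$ have simple normal crossings.
\end{enumerate}
\end{say}

The two main steps are the following.

\begin{prop}\label{3fold.prop}
Let $(Z,z)$ be a 3-dimensional, complete, local, log canonical scheme with admissible
residue field $\kappa$. Assume that $U:=Z\setminus\{z\}$ is klt, and that the index $q$ of $K_Z$
is a power of $p$. Then either $H^1(U,\omega_U^{[m]})=0$ for every $m$, or $q=1$ and there is a
projective, birational morphism $Y\to Z$, an isomorphism over $U$, whose reduced fiber $B$ over $z$
has the following properties.
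\begin{enumerate}
\item\label{3fold-a} There are ideals $I_B=I_1\supset I_2\supset\cdots$, cofinal with the powers of
$I_B$, such that $I_BI_j\subset I_{j+1}$ and $H^i(Y,I_j/I_{j+1})=0$ for $i>0$.
\item\label{3fold-b} The restrictions $H^1(B,\cO_B)\leftarrow H^1(Y,\cO_Y)\to H^1(U,\cO_U)$ are isomorphisms.
\item\label{3fold-c} $B$ is geometrically reduced and connected, and $\Pic^0_{B/\kappa}$ is a
semi-Abelian variety; in particular it is smooth.
\end{enumerate}
\end{prop}

\begin{lem}\label{lift.lem}
Let $(A,\m)$ be a complete, local domain with residue field $\kappa$, and $0\neq h\in\m$. Let $U_n$ be the
punctured spectrum of $A/h^n$. Assume that $U_1=Z\setminus\{z\}$, where $Z$ is finite over $A/h$, has the same
residue field, and is as in the second alternative of Proposition~\ref{3fold.prop}. Then
$H^1(U_n,\cO)\to H^1(U_1,\cO)$ is surjective for every $n$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
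A divisor $w$ centered in $X_0$ has $\ld_X(w)\geq w(t)>0$. So the non-klt locus of $X$ is a union of
horizontal curves. By \eqref{use-CM}, the $\omega_X^{[m]}$ are CM at the non-closed points of $X_0$.
Also, $X_0$ is reduced, and nodal in codimension 1 \cite[Theorem~2.31]{K-sing}. By adjunction, it remains to prove that
$\depth_x\omega_X^{[m]}\geq3$ at every closed point $x\in X_0$, and that the depth is 4 if $X$ is klt.

Localize at $x$. After a quasi-\'etale cyclic cover of degree prime to $p$, the index of $K_X$ is a
power of $p$. This preserves the assumptions, and the old $\omega^{[m]}$ are direct summands of the new ones.

Choose an irreducible curve through $x$ in $X_0$, at whose generic point $X_0$ is regular. Let
$\fp=(g_1,\dots,g_r)\subset\cO_{X,x}$ be its ideal; thus $t\in\fp$. Localize $X\times\Aff^r$ at the
generic point of $x\times\Aff^r$, and let $H$ be the hypersurface defined there by
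$$
h:=s_1g_1+\cdots+s_rg_r.
$$
Away from $V(\fp)$, it is a localization of an affine space bundle over $X$. Only one point of the
localized $X\times\Aff^r$ lies over the generic point of any given curve of $X$. For the curve $V(\fp)$, this is a
regular point of $H$; for other curves it does not lie on $H$. So $H$ is normal and klt outside its closed point.

The normalization of $H$ is log canonical. To see this, let $v$ be a divisor over the closed point, write
$v|_{k(X)}=ew$, and assume that $w(g_1)$ is the smallest of the $w(g_i)$. The function field of $H$ is
$k(X)(s_2,\dots,s_r)$. If $\Omega$ generates $K_X$ as a $\Q$-line bundle, then
$g_1^{-1}\Omega\wedge ds_2\wedge\cdots\wedge ds_r$ generates $K_H$. By \eqref{use-val},
$$
\ld_H(v)\geq e\bigl(\ld_X(w)-w(g_1)\bigr)\geq e\bigl(\ld_X(w)-w(t)\bigr)\geq0 .
$$

Let $(A,\m)$ be the completed strict Henselization of the localized $X\times\Aff^r$. It is normal of
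dimension 4, its residue field $\kappa=k(s_1,\dots,s_r)^{\rm sep}$ is admissible, and depths can be computed on $A$.
The punctured spectrum $U_1$ of $A/h$ is connected by Grothendieck's theorem. So the normalization $Z$ of $A/h$ is local,
with punctured spectrum $U_1$. Since $k$ is algebraically closed, a branch of $V(\fp)$ gives an arc
$\Spec\kappa[[\tau]]\to\Spec A/h$ with generic point in $U_1$. It lifts to $Z$, so the residue field of $Z$ is $\kappa$.
We apply Proposition~\ref{3fold.prop} to $Z$.

In the first alternative, $F:=\omega_A^{[m]}$ satisfies $H^2_\m(F/hF)=H^1(U_1,\omega_{U_1}^{[m]})=0$. So $h$ acts
surjectively on $H^2_\m(F)$, which has finite length since $F$ is $S_2$. It acts injectively on
$H^3_\m(F)$, whose elements are killed by powers of $h$. Thus both groups vanish and $F$ is CM.

In the second alternative we argue as in \cite{KK}. Lemma~\ref{lift.lem} and the $h$-adic filtration show that
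all the maps $H^2_\m(A/h^{n+1})\to H^2_\m(A/h^n)$ are surjective. Hence the maps
$$
h^n\colon H^3_\m(A/h)\to H^3_\m(A/h^{n+1})
$$
are injective. Every element of $H^3_\m(A)$ is killed by some $h^n$, so $H^3_\m(A)\to H^3_\m(A/h)$ is zero.
By local duality, this says that $\omega_A/h\omega_A\cong\omega_{A/h}$. Now $\omega_{A/h}=\omega_Z\cong\cO_Z$.
Lift a generator of $\omega_Z$ to $\omega_A$. The zero divisor of the lift is disjoint from $U_1$, so it is empty.
Thus $\omega_A\cong A$, and $A/h\cong\omega_{A/h}$ is $S_2$. So every $\omega_A^{[m]}$ is free, of depth $\geq3$.
If $X$ is klt, then $H^3_\m(A)$ has finite length by \eqref{use-CM}. Since $h$ acts surjectively on it, $A$ is CM.

The claim for $p\leq7$ is Example~\ref{sharp.exmp}.
\end{proof}

The idea of using torsion points in local Lefschetz theorems is from \cite{K-lef}.

\begin{say}[\textbf{Proof of Lemma~\ref{lift.lem}}]
Let $P\subset\Pic^0_{B/\kappa}$ be a dense, affine, open subset with \'etale coordinates $y_1,\dots,y_g$. Lift it to an
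\'etale algebra over $A[y_1,\dots,y_g]$, and let $A'$ be the $\m$-adic completion of this algebra. It is flat over $A$;
we denote base change to $A'$ by a prime. A \emph{point} is an $A$-algebra map $a\colon A'\to A$. Every
element of $P(\kappa)$ is the reduction $\bar a$ of a point.

By \eqref{3fold-a} and Grothendieck's existence theorem, $\Pic(Y)=\Pic(B)$ and $\Pic(Y')=\Pic(B\times P)$. Thus the
Poincar\'e bundle extends to $Y'$. Let $\cL_1$ be its restriction to $U_1'$. We show by induction that it lifts to a line bundle
$\cL_n$ on $U_n'$. This proves the lemma. Indeed, the logarithmic $\partial/\partial y_i$-derivatives of the transition
functions of $\cL_n$, evaluated at a point $a$, give classes in $H^1(U_n,\cO)$. By \eqref{3fold-b} and \eqref{3fold-c},
their images $\xi_i(a)$ form a basis of $H^1(U_1,\cO)$.

The obstruction to lifting $\cL_n$ to $U'_{n+1}$ is a class
$$
o\in H^2(U_1',\cO)=H^2(U_1,\cO)\otimes_AA'.
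$$
Its value $o(a)$ is the obstruction to lifting $\cL_n(a)$, and it depends only on $a$ modulo $h$.
For $1\leq j<n$ and $c_i\in A$, let $a'\equiv a \bmod h^j$ be the point with coordinates $a(y_i)+h^jc_i$.
Then $\cL_n(a')\otimes\cL_n(a)^{-1}$ lifts to $U_{n+1}$, and its restriction to $U_{j+1}$ is the class
$1+h^j\sum c_i\xi_i(a)$. These bundles generate the kernel of $\Pic(U_n)\to\Pic(U_1)$. Hence every element of this
kernel lifts to $U_{n+1}$.

If $\bar a$ has finite order prime to $p$, then so does $\cL_1(a)$, and it lifts to $U_{n+1}$. By the previous
paragraph, $\cL_n(a)$ lifts as well, so $o(a)=0$.

Suppose that $o\neq0$. Choose a submodule $N\subset H^2(U_1,\cO)$ of minimal finite length such that $o\in N\otimes A'$, and a
surjection $N\to\kappa$. The image of $o$ is a non-zero function on $P$ that vanishes at all prime-to-$p$ torsion points.
These points are dense in a semi-Abelian variety, a contradiction. \qed
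\end{say}

Proposition~\ref{3fold.prop} rests on the following properties of surfaces.

\begin{prop}\label{surf.prop}
Let $(S,C)$ be a projective, dlt surface pair such that $\kappa:=H^0(S,\cO_S)$ is admissible. Assume that $C$ is reduced,
$S$ is regular along $C$, and $K_S+C\sim0$. Then $S$ is geometrically integral, and the following hold.
\begin{enumerate}
\item\label{surf-a} $H^i(S,\cO_S(K_S+\lceil L\rceil))=0$ for $i>0$ and every ample $\Q$-divisor $L$ whose fractional part is supported on $C$.
\item\label{surf-b} If $C=0$, then $H^1(S,\cO_S)=0$ or $S$ is an Abelian surface.
\item\label{surf-c} If $C\neq0$, then its components are smooth and meet in $\kappa$-points. Either $S$ is rational, and $C$ is a
cycle of rational curves or an elliptic curve; or there is a fibration $S\to T$ onto an elliptic curve such that
$\Pic^0_S=\Pic^0_T$ and $C\to T$ is \'etale of degree $2$.
\end{enumerate}
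\end{prop}

\begin{say}[\textbf{Proof of Proposition~\ref{3fold.prop}}]
If $Z$ is klt, we are done by \eqref{use-CM}. Otherwise take $(Y,B)$ as in \eqref{use-dlt}; then $B=\sum B_i$ is the reduced fiber over $z$.
The filtration argument below follows \cite{HW,AB}.

Assume first that $q=1$, so $K_Y+B\sim0$. Let $S$ be a component of $B$, and set $C:=(B-S)|_S$. All differents are $\Z$-divisors.
By \eqref{use-diff}, $Y$ is regular at the generic point of every curve in $S$, and $S$ is regular along $C$.
So Proposition~\ref{surf.prop} applies to $(S,C)$. If $D$ is a $\Z$-divisor supported on $B$, then
$\cO_Y(D)/\cO_Y(D-S)$ is $S_2$ by \eqref{use-CM}. Hence it equals $\cO_S(D_S)$, where $D_S\sim_\Q D|_S$.
For $D=-S$, lift a generator of this sheaf at a point of $C$. The divisor of the lift is $S+F$, where $F$ is $\Q$-Cartier and
locally contains no curve of $S$. So $F$ misses the point and $S$ is Cartier there. Thus $(Y,B)$ has simple normal crossings along $C$.

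Choose real numbers $a_i>0$, linearly independent over $\Q$, such that $M:=-\sum a_iB_i$ is ample. The ideals
$\cO_Y(-\sum\lceil\lambda a_i\rceil B_i)$, for $\lambda>0$, form our sequence $I_j$. At each jump, $\lambda a_i$ is an integer for exactly one
component $S$. The quotient is $\cO_S(D_S)$, where
$$
D_S\equiv K_S+\lambda M|_S+\textstyle\sum_{B_i\neq S}\{\lambda a_i\}B_i|_S .
$$
After a rational perturbation of the coefficients, \eqref{surf-a} gives \eqref{3fold-a}.

By the theorem on formal functions, $H^i(Y,\cO_Y(-B))=0$ for $i>0$. So $H^0(B,\cO_B)=\kappa$ and $H^1(Y,\cO_Y)=H^1(B,\cO_B)$.
Since $Y$ is CM and $\omega_Y\cong\cO_Y(-B)$, duality gives $H^i_B(Y,\cO_Y)=0$ for $i\leq2$. This proves \eqref{3fold-b}.

If $B$ is irreducible, then \eqref{3fold-c} follows from \eqref{surf-b}. Otherwise, by \eqref{surf-c}, all strata of $B$ have the
same field of constants, which must be $H^0(B,\cO_B)=\kappa$. Let $\Delta$ be the dual complex. If $B$ has a triple point, then all
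strata are rational and $\Delta$ is a closed surface. Thus $H^1(B,\cO_B)=H^1(\Delta,\kappa)$. Since $H_1(\Delta,\Z)$ has no odd torsion,
$\Pic^0_B$ is the torus $H^1(\Delta,\Z)\otimes\Gm$.

If there are no triple points, then the double curves $C_j$ are elliptic, and $\Delta$ is an interval or a circle. Then $\Pic^0_B$ is an
extension by a torus of the identity component of
$$
N:=\ker\bigl[\textstyle\prod\Pic^0_{B_i}\to\prod\Pic^0_{C_j}\bigr].
$$
If some $B_i$ is rational, then $N$ is \'etale. If not, and $\Delta$ is an interval, then $N$ is an iterated fiber product of \'etale isogenies.
If $\Delta$ is a circle, then $N=\ker(1-\phi)$ for an automorphism $\phi$ of an elliptic curve, and $\deg(1-\phi)\leq4$.
So $N$ is always smooth and proper, which proves \eqref{3fold-c}.

Now assume that $q>1$. Let $\theta$ be a generator of $\omega_Z^{[q]}$. The algebra $\bigoplus_{m\in\Z}\omega_Z^{[m]}$ is finite over
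$\cO_Z[\theta^{\pm1}]$. Base change it to the completed strict Henselization of $\cO_Z[\theta^{\pm1}]$ at the generic point of the closed fiber.
We get a normal, local scheme $Z^\sharp$ with admissible residue field. In the same way, $\bigoplus_m\cO_Y(m(K_Y+B))$ gives
$(Y^\sharp,B^\sharp)\to Z^\sharp$, with $K_{Y^\sharp}+B^\sharp\sim0$. The morphism $Y^\sharp\to Y$ is regular over the normal crossing locus of $(Y,B)$.
So $(Y^\sharp,B^\sharp)$ is dlt by \eqref{use-val}, and it is a modification as in \eqref{use-dlt}.

By the first part, $H^1(U^\sharp,\cO)$ is the Lie algebra of the semi-Abelian variety $\Pic^0_{B^\sharp}$. The grading gives an action of $\mu_q$
on everything, and the weight spaces of $H^1(U^\sharp,\cO)$ are faithfully flat base changes of the $H^1(U,\omega_U^{[m]})$. A connected group scheme acts trivially
on a semi-Abelian variety, if it acts by group automorphisms. Thus $H^1(U,\omega_U^{[m]})=0$ for $q\nmid m$. Finally, $H^1(U,\cO_U)$ is Matlis dual to
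$H^1(U,\omega_U)=0$. \qed
\end{say}

It remains to prove Proposition~\ref{surf.prop}. In \eqref{surf-a}, the vanishing of $H^2$ is clear, and $H^1$ is dual to
$H^1(S,\cO_S(-\lceil L\rceil))$.

\begin{say}[\textbf{Proof of Proposition~\ref{surf.prop} when $C\neq0$}]
Apply \eqref{use-surf} to the minimal resolution of $S$. If we end with a fibration over $T$, then $C$ has degree 2 over $T$. So $T$ has genus
$\leq1$, and it is smooth. Thus the resolution is an iterated blow-up of a smooth surface with $h^1(\cO)\leq1$.

Let $S_j$ be an intermediate surface and $C_j\sim-K_{S_j}$ the image of $C$. It is a nodal curve, and
$h^0(\cO_{C_j})\leq1+h^1(\omega_{S_j})\leq2$. So each connected component has field of constants $\kappa$. Having trivial dualizing sheaf, it is
an elliptic curve, or a cycle of rational curves with $\kappa$-rational nodes. No such curve lies in a fiber over $T$. This gives \eqref{surf-c}.

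It also shows that $S_j$ is smooth along $C_j$. The next center lies on $C_j$, so over $\bar\kappa$ its ideal has the form $(x,y^{p^e})$, with $e\geq 0$.
The blow-up of such an ideal is normal. Hence $S$ is geometrically normal, and \eqref{surf-a} follows from \eqref{use-Kaw}. \qed
\end{say}

If $C=0$ and $S$ is geometrically canonical, then $S_{\bar\kappa}$ is an Abelian surface or a K3 surface with Du~Val singularities.
In the latter case the resolution need not lift with its exceptional curves when $p\leq19$; see \cite{Kawakami}. Nevertheless, vanishing holds.

\begin{lem}\label{K3.lem}
Let $S$ be a K3 surface with Du~Val singularities over an algebraically closed field of characteristic $p\geq11$. Then
$H^1(S,\cO_S(-L))=0$ for every ample $\Z$-divisor $L$.
\end{lem}

\begin{proof}
Assume the contrary. Replacing $L$ by some $p^eL$, we may also assume that $H^1(S,\cO_S(-pL))=0$. The $p$th power of a non-trivial cocycle
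is then a coboundary $g_i-g_j$. As in \cite{Ekedahl}, the $dg_i$ glue to a non-zero section $\eta$ of $\Omega^{[1]}_S(-pL)$.
If $\sigma\in H^0(S,\cO_S(L))$, then $\sigma^p\eta$ is a section of $F_*\cO_S/\cO_S$. This sheaf has no sections since $H^1(S,\cO_S)=0$. Thus
\begin{equation}\label{K3.eq1}
\chi(L)\leq-1\quad\text{and}\quad\chi(pL)=h^0(pL)\leq h^0\bigl(\Omega_S^{[1]}\bigr).
\end{equation}
For a singular point $x$, let $r_x-1$ be the number of exceptional curves over it. Riemann--Roch says that
$$
\chi(D)=2+\tfrac12D^2-\tfrac12\textstyle\sum_xc_x(D),
$$
where $c_x(D)$ is the minimal norm in the class of $D$ in the discriminant group of the root lattice. We have
$c_x(D)\leq\frac12(r_x-1)$. Write $4c_x(L)=r_x-\delta_x$. For type $A$, we have $\delta_x=e_x^2/r_x$ for an integer $e_x\equiv r_x\bmod2$.
For types $D$ and $E$, we have $\delta_x\geq1$.

Call $x$ \emph{wild} if $p$ divides its discriminant; that is, $x$ has type $A$ and $p\mid r_x$. From now on we only count points that are wild or
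where $L$ is not Cartier. With $n:=\sum r_x$, we get
\begin{equation}\label{K3.eq2}
n=16-8\chi(L)+4L^2+\textstyle\sum\delta_x>24 .
\end{equation}

Let $\tilde S$ be the minimal resolution, with exceptional divisor $E$. By the extension theorem of \cite{Graf}, valid for $p\geq7$, we have
$H^0(\Omega_S^{[1]})=H^0(\Omega^1_{\tilde S}(\log E))$. Since $H^0(\Omega^1_{\tilde S})=0$, taking residues embeds this space into the kernel of the
intersection matrix of $E$ modulo $p$. So its dimension is at most the number of wild points. If there are none, then
$H^2(T_{\tilde S}(-\log E))=0$ and $(\tilde S,E)$ lifts modulo $p^2$, so vanishing holds as in \eqref{use-Kaw}.

As $E$ has at most 21 components, two wild points, or a wild point with $r_x>p$, would give $n\leq24$. So there is exactly one wild point, of type $A_{p-1}$.
If the Picard group of the smooth locus had $\ell$-torsion for a prime $\ell\neq p$, the corresponding cyclic cover would be a counterexample with $\ell$ wild points.
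So it has no such torsion. Let $\Lambda$ be the root lattice of the points that we count, and set $d:=22-\rank\Lambda\geq1$. Then $\Lambda\otimes\Z_\ell$ is primitive in the
unimodular lattice $H^2(\tilde S,\Z_\ell(1))$. Hence at most $d$ of the points have discriminant divisible by $\ell$.

There are $n-23+d$ non-wild points, of total rank $23-d-p\leq12-d$. Since $pL$ is Cartier at the wild point, \eqref{K3.eq1} gives
$p^2L^2\leq\frac{11}2-2$. Thus $0<4L^2<\frac18$.

If $n\geq26$, then at least 3 of the non-wild points have odd discriminant. Using $\ell=2,3,5$, the total rank of the non-wild points is at least 13 if $d=1$,
at least 10 if $d=2$, and at least $d+6$ if $d\geq3$. So $p=11$, $n=26$, and they are $2A_1+2A_2+A_4$ or $3A_1+3A_2$. The only possible values of
$\sum\delta_x$ below 2 are then $\frac{13}{15}+\frac1{11}$, $\frac{13}{15}+\frac9{11}$, $1+\frac1{11}$ and $1+\frac9{11}$. But \eqref{K3.eq2} requires $\frac{15}8<\sum\delta_x<2$.

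If $n=25$, then $\frac78<\sum\delta_x<1$, so all points have type $A$. By Cauchy--Schwarz, $(\sum|e_x|)^2\leq25\sum\delta_x<25$.
The sum $\sum|e_x|$ is odd, hence at most 3. At least 3 of the $r_x$ are odd, including $p$. So these have $|e_x|=1$ and the other $e_x$ vanish.
Then $\sum\delta_x\leq\frac23+\frac1{11}<\frac78$, a contradiction.
\end{proof}

Finally, we deal with surfaces that are not geometrically canonical. Such surfaces are also studied in \cite{WZ}, where geometrically non-normal
examples are given for $p\leq7$. For our purposes we need a bound on the Picard number.

\begin{say}[\textbf{Inseparable base change}]\label{insep.say}
Let $S$ be a normal, projective surface such that $\kappa=H^0(S,\cO_S)$ is admissible. Pick $s\in\kappa\setminus\kappa^p$, and set $\kappa':=\kappa(s^{1/p})$.
Then $S':=S_{\kappa'}$ is integral; let $\pi\colon Y\to S$ be its normalization. Let $\Gamma$ be the divisor of zeros of $ds\in H^0(S,\Omega^1_{S/\mathbb F_p})$,
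and $\Gamma'$ the divisor of poles of the $\cO_S$-linear derivation $\partial:=d/ds^{1/p}$ on $Y$.

At the generic point of a curve $G\subset S$, we have $\cO_Y=\cO_S[w]$, where $b:=w^p$ is either a uniformizer, or a unit whose residue is not a $p$th power.
In the first case we call $G$ \emph{ramified}. Its reduced preimage $G'$ is then birational to $G$, and $\pi^*G=pG'$. Otherwise $\pi^*G=G'$.
We have $ds=(\partial w)^{-p}db$, and the conductor is $(\partial w)^{1-p}$; compare \cite{PW}. Thus
\begin{equation}\label{insep.eq}
\pi^*\Gamma=p\Gamma'\quad\text{and}\quad K_Y=\pi^*K_S-(p-1)\Gamma' .
\end{equation}
In particular, unramified curves appear in $\Gamma$ with multiplicity divisible by $p$.
\end{say}

\begin{lem}\label{bad.lem}
In the setting of Paragraph~\ref{insep.say}, assume that $S$ is regular, $K_S\sim0$, and $S'$ is not canonical. Let $W\to Y$ be the minimal resolution.
Then $p=11$, $\rho(S)\leq2$, $W$ is a smooth, rational surface over $\kappa'$, and $H^0(Y,\cO_Y(\Gamma'))=\kappa'$.
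\end{lem}

\begin{proof}
We also write $\pi$ for $W\to S$. A generator $\Omega$ of $\omega_{S'}$ has divisor $-D$ on $W$, where $D\neq0$ and $D\geq(1-\frac1p)\pi^*\Gamma$.
Until the last step, we view $W$ as a surface over $\kappa'':=H^0(W,\cO_W)$. Degrees on a curve are taken over the field of constants of its normalization.

\medskip
\emph{Step 1: $W$ is rational.} By \eqref{use-surf}, we may assume that $W$ is birationally ruled over a curve $T$. The divisor $D$ has degree 2 over $T$.
By \eqref{insep.eq}, a horizontal component $E$ of $D$ is $\pi$-exceptional. Thus $E$ is a purely inseparable cover of a projective line over some finite extension of $\kappa$.
If $E$ has multiplicity 1, then $\deg\omega_E\leq0$ and $g(T)\leq1$. Otherwise $E\cong T$ has multiplicity 2. Let $\m$ be the maximal ideal of $S'$ at the image of $E$.
By Grauert--Riemenschneider vanishing for surfaces, every section of $\omega_E$ is the residue of a form with a simple pole along $E$ and no other poles nearby.
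Such a form is $f\Omega$ for some $f\in\m$, and its residue vanishes if $f\in\m^2$. Since $S'$ has embedding dimension $\leq3$, we get $g(T)\leq3$.
In both cases $T$ is smooth. It is dominated by $E$, so $T\cong\PP^1$.

It follows that $H^1(W,\omega_W)=0$, so $H^0(D,\cO_D)=\kappa''$. In particular, $D$ and $\Gamma$ are connected.

\medskip
\emph{Step 2: $\Gamma$ is zero or negative definite.} A curve of negative self-intersection on $S$ is a $\PP^1$ over its field of constants, with normal bundle of degree $-2$.
So, after contracting $\Gamma$, the image of $D$ is a regular or Du~Val point $P$. Moreover, $s$ is a $p$th power in its residue field.
If $\Gamma=0$, this holds since $S'$ is singular over $P$. If $\Gamma\neq0$, the residue field is the common field of constants of the components of $\Gamma$, and $ds$ vanishes on them.

Write $s=a^p+f$, where $f\in\m_P$. The function $f^{1/p}$ vanishes on $\Supp D$. Since $H^0(D,\cO_D)$ is a field, it vanishes on $D$. That is, $f^{1/p}\Omega$ is a regular form.
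For any divisor $v$ over $P$, the form $ds=df$ vanishes to order $\geq v(f)-1$. Applying \eqref{insep.eq} to a model where $v$ appears, we get
$$
\tfrac1pv(f)+\ld(v)-1-\bigl(1-\tfrac1p\bigr)\bigl(v(f)-1\bigr)\geq0,
\quad\text{so}\quad \ld(v)>\bigl(1-\tfrac2p\bigr)v(f).
$$
A component of $\Gamma$ has $\ld(v)=1$ and $v(f)\geq2$. So $\Gamma=0$, and $f$ has log canonical threshold $>1-\frac2p\geq\frac9{11}$ at the regular point $P$.
Thus $(f=0)$ is regular or has a node, or $p=11$ and it has an ordinary cusp. The first two cases give canonical points of $S'$. So the singularity is $z^{11}=y^2+x^3$.

This is a non-minimal Weierstrass equation of a fiber of type $II^*$. Its minimal resolution has 9 exceptional curves, and $K_W^2=D^2=-1$.
Therefore $W$ is obtained from $\PP^2$ or a Hirzebruch surface by blowing up points of total degree $\leq10<p$. These are rational points, so $W$ is smooth and $\rho(W)=11$.
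Hence $\rho(S)=\rho(Y)\leq2$.

\medskip
\emph{Step 3: otherwise $\Gamma$ supports a curve of Kodaira type.} By this we mean an irreducible curve of self-intersection 0, or an extended Dynkin configuration of $(-2)$-curves.

Let $G$ be a component of $\Gamma$. Let $g$ and $\gamma$ be the degrees of $G$ and $\Gamma$ on $G$. Then $g$ is even. Suppose that $g>0$, so $\gamma\geq g\geq2$.
On the normalization of $G'$, the divisor $K_Y+G'$ has degree $\deg K+\deg\Diff\geq-2$. If $G$ is unramified, this degree is $\leq2-p$, which is impossible.
If $G$ is ramified, it equals $-(1-\frac1p)\gamma+\frac gp$. This forces $\gamma=g=2$ and $\deg\Diff=\frac4p<\frac12$, contradicting \eqref{use-diff}.

So we may assume that all components are $(-2)$-curves. Then $\Omega^1_{G/\mathbb F_p}$ is the sum of $\cO(-2)$ and a trivial bundle. Restrict $ds\colon\cO_S(\Gamma)\to\Omega^1_{S/\mathbb F_p}$ to $G$.
If $G$ is unramified, we get a non-zero map to $\Omega^1_{G/\mathbb F_p}$, so $\gamma\leq0$. If $G$ is ramified, we get a non-zero map to the conormal bundle $\cO(2)$, so
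\begin{equation}\label{bad.eq}
\gamma=2-(\text{number of zeros of this map}).
\end{equation}
Let two ramified components meet with contact order $j<p$. Choose a coefficient field and formal coordinates in which they are $y=0$ and $y=x^j$. Let $\eta$ be $ds$ divided by an equation of $\Gamma$,
viewed as a form over the coefficient field. It is conormal to both curves. So $\eta=\alpha\,dy+y\beta\,dx$, where $j\alpha+x\beta$ vanishes on $y=x^j$. Thus $\alpha(0)=0$, and the intersection point counts as a zero in \eqref{bad.eq}.

For two intersecting components $G_1,G_2$, let $a\geq b$ be the degrees of $G_2$ on $G_1$ and of $G_1$ on $G_2$. Then $a/b$ is a power of $p$. If $a\leq2$ for all such pairs, then $\Gamma$,
not being negative definite, contains an extended Dynkin configuration. So assume that $a\geq3$, and let $n_1,n_2$ be the multiplicities in $\Gamma$. Then
$$
an_2-2n_1\leq\gamma_1\leq2\quad\text{and}\quad bn_1-2n_2\leq\gamma_2\leq2 .
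$$
These are incompatible with $a\geq11b$. So $a=b$ and $(a-2)(n_1+n_2)\leq\gamma_1+\gamma_2\leq4$. Thus both curves are ramified and $a\leq4$, which gives $\gamma_i\leq1$.
Then $a=3$ and $n_i=\gamma_i=1$. So the curves meet in a single point, with $j=3$, no other component passes through it, and the zero there is simple.
Give $x,y$ the weights $1,3$. The leading term of $ds$ is a non-zero multiple of $y(y-x^3)(x\,dy-3y\,dx)$. Its differential is $10\,y(y-x^3)\,dx\wedge dy\neq0$, but $ds$ is closed.

\medskip
\emph{Step 4: $\Gamma$ supports a curve of Kodaira type.} Let $G=\sum m_iG_i$ be this curve with its usual multiplicities, so $G$ is nef, $G^2=0$ and $m_i\leq6$.
If $\Gamma\cdot G>0$, then $K_W\cdot\pi^*G<0$. By Riemann--Roch, a multiple of $G$ then defines a fibration of $S$. Its generic fiber has genus 1, so it is smooth, and $ds$ does not vanish on it.
This contradicts $\Gamma\cdot G>0$. So $\Gamma\cdot G=0$, and $\Gamma=\sum n_iG_i$ by connectedness.

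Let $\sigma\colon W\to W_0$ be obtained by contracting $(-1)$-curves over $G$ as long as possible. Then $D_0:=\sigma_*D\sim-K_{W_0}$ is orthogonal to all remaining curves over $G$, so $K_{W_0}^2=0$.
As in Step 2, $W_0$ is smooth and $\rho(W_0)=10$. Since $D_0$ has degree 1 on a $(-1)$-curve, it is a curve of Kodaira type with its usual multiplicities.
Write $\pi^*G=c\,\sigma^*D_0$, where $c\in\Z$. On a fiber $F$ of a ruling of $W_0$, we have $(1-\frac1p)\pi^*\Gamma\cdot F\leq2$, hence $\pi^*\Gamma\cdot F\leq2$. As $G\leq6\Gamma$, we get $c\leq6$.

Let $\mu_i$ be the multiplicity of $G_i'$ in $\sigma^*D_0$, and $k_i\geq0$ its discrepancy over $W_0$. Its multiplicity in $D$ is $\mu_i-k_i\geq p-1$.
If $G_i$ were unramified, then $c\mu_i=m_i\leq6$. So all $G_i$ are ramified, and $c\mu_i=pm_i$. Since some $m_i=1$, we get $c=1$ and
$$
(p-1)n_i=pm_i-k_i,\quad\text{so}\quad 1\leq n_i\leq m_i .
$$
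Suppose that $G$ is not reduced. Then its support has normal crossings, and \eqref{bad.eq} gives $(\Gamma+\sum G_j)\cdot G_i\leq0$ for all $i$. So $n_i+1=\lambda m_i$ for some $\lambda$.
A component with $m_i=1$ gives $\lambda=2$, and then one with $m_i>1$ violates $n_i\leq m_i$.

Thus $m_i=n_i=k_i=1$ and $\mu_i=p$. That is, each $G_i'$ is obtained by blowing up a point where $D_0$ has multiplicity $p$.
Among all curves of Kodaira type, there is only one point of multiplicity $\geq11$: the intersection of the components of multiplicities 5 and 6 in $II^*$.
So $p=11$, $G$ is irreducible and, by the minimality of $W$, the map $\sigma$ is the blow-up of this point. Hence $W$ is smooth and $\rho(S)\leq11-9=2$.
A section of $\cO_Y(\Gamma')$ has poles bounded by $\lfloor\frac1{11}\sigma^*D_0\rfloor$, which is a $(-1)$-curve. So it is constant.

\medskip
In all cases $H^0(Y,\cO_Y(\Gamma'))=\kappa''$. Thus $\partial$ maps $\kappa''$ to itself, with kernel $\kappa$. Since $\partial^p=0$, we get $\kappa''=\kappa'$.
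\end{proof}

\begin{say}[\textbf{Proof of Proposition~\ref{surf.prop} when $C=0$}]
If $S$ is geometrically canonical, use Lemma~\ref{K3.lem}, or vanishing on Abelian surfaces. Otherwise, after a finite extension of $\kappa$, we may assume that $S$ is canonical,
but $S'=S_{\kappa'}$ is not, for some $\kappa'=\kappa(s^{1/p})$. Lemma~\ref{bad.lem} applies to the minimal resolution $\tilde S$. So the normalization $Y$ of $S'$ has a smooth, rational resolution.
Hence $S$ is geometrically integral, $Y$ is geometrically normal, and $H^1(Y,\cO_Y)=0$. Either $K_Y\not\sim0$, or $Y=S'$ is not canonical. So $H^1(Y,\cO_Y(-\pi^*L))=0$ by \eqref{use-Kaw}.

A class $\xi\in H^1(S,\cO_S(-L))$ is therefore given by a cocycle $\tau_i-\tau_j$, where the $\tau_i$ are local sections of $\cO_Y(-\pi^*L)$.
The $\partial\tau_i$ glue to a section of $\cO_Y(\Gamma'-\pi^*L)$. A general line or ruling on the minimal resolution of $Y$ gives a nef curve $F$ with $-K_Y\cdot F\leq3$.
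By \eqref{insep.eq}, $\Gamma'\cdot F\leq\frac3{10}$. Since $\rho(\tilde S)\leq2$, the only possible singularity of $S$ is one $A_1$ point. So $2L$ is Cartier and $\pi^*L\cdot F\geq\frac12$.
Thus $\partial\tau_i=0$, the $\tau_i$ come from $S$, and $\xi=0$.

For \eqref{surf-b}, run the same argument on $\tilde S$ with $L=0$. By Lemma~\ref{bad.lem}, the $\partial\tau_i$ glue to a constant in $\kappa'$. It is killed by $\partial^{p-1}$, so it equals $\partial c$ for some $c\in\kappa'$.
The $\tau_i-c$ come from $\tilde S$. Hence $H^1(S,\cO_S)=H^1(\tilde S,\cO_{\tilde S})=0$. \qed
\end{say}

\end{document}
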